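\documentclass[reqno,12pt]{amsart}

\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage{hyperref}
\usepackage{a4wide}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\rho}{\varrho}
\DeclareMathOperator{\Mod}{mod}
\renewcommand{\bmod}[1]{\,(\Mod{#1})}

\begin{document}

\title[Pairs of shifted primes]{Pairs of shifted primes that are sums of two squares}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $a$ be any non-zero integer. We prove unconditionally that there are
infinitely many primes $p$ for which $p+a$ and $p+b$ are both sums of two
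squares, for every locally admissible $b$ outside a set whose size is bounded by
an absolute constant. We apply this to prime values of quadratic polynomials on
integer matrices of fixed determinant.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cS$ be the set of integers that are sums of two squares. Given integers $a$
and $b$, with $a\neq0$, this paper is concerned with the counting function
$$
\pi(x;a,b)=\#\{p\leq x:\ p+a\in\cS,\ p+b\in\cS\},
$$
where $p$ runs over primes. If $a$ and $b$ are even and incongruent modulo $4$,
then one of $p+a$ and $p+b$ is $3$ modulo $4$ for every odd $p$. We call the pair
$(a,b)$ \emph{admissible} in all other cases, and one then expects $\pi(x;a,b)$ to
be unbounded.

The problem with a single shift is well understood. That $p+a\in\cS$ for
infinitely many $p$ was shown by Hooley \cite{H57} under the generalised Riemann
hypothesis, and by Linnik \cite{Lin} unconditionally. Iwaniec \cite{I72} found the
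order of magnitude of the number of such primes up to $x$. Two shifts were
considered by Friedlander and Iwaniec \cite{FI}, whose hyperbolic prime number
theorem corresponds to $(a,b)=(-2,2)$. Their lower bound assumes that the primes
have level of distribution close to $1$. The difficulty is that each of the two
conditions, taken alone, already uses the whole range of the Bombieri--Vinogradov
theorem.

We shall remove the hypothesis on primes, at the price of a bounded number of
exceptions for the second shift. The first shift is arbitrary.

\begin{theorem}\label{t:1}
There is an absolute constant $K$ with the following property. For each integer
$a\neq0$, there are at most $K$ integers $b$ such that $(a,b)$ is admissible and
$\pi(x;a,b)$ remains bounded as $x\to\infty$.
\end{theorem}

For example, for all but at most $K$ integers $b$ there are infinitely many primes
that can be written both as $x_1^2+x_2^2+1$ and as $x_3^2+x_4^2-b$.

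It is instructive to compare this with what other unconditional methods give. The
Maynard--Tao sieve \cite{May}, applied to primes congruent to $1$ modulo $4$, shows
that $\pi(x;a,b)$ is unbounded for some pairs with $0,a,b$ distinct, but neither
shift can be prescribed. Work on correlations of arithmetic functions averaged
over the shifts, such as \cite{LT,MRT}, needs the range of the shifts to grow with
$x$, and so gives no information about any fixed $b$. McGrath \cite{McG} does
treat a bounded set of shifts. He divides it into boxes and finds translates
having a sum of two squares in every box, but his patterns contain no prescribed
prime.

Theorem \ref{t:1} follows at once from the case $\ell=1$ of our main result.

\begin{theorem}\label{t:2}
For each $\ell\geq1$ there is a constant $K(\ell)$ with the following property.
Let $a\neq0$ and let $\cB$ be a set of at least $K(\ell)$ integers $b$ for which
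$(a,b)$ is admissible. Then, for all sufficiently large $x$, there are
$$
\gg_{a,\cB}\frac{x}{(\log x)^{K(\ell)}}
$$
primes $p\leq x$ such that $p+a\in\cS$ and such that $p+b\in\cS$ for at least
$\ell$ elements $b\in\cB$.
\end{theorem}

Our argument does not identify the exceptional shifts, if there are any. In
particular we do not decide the individual case $(a,b)=(-2,2)$. Nor do we obtain
the expected order of magnitude $x/(\log x)^2$ for $\pi(x;a,b)$.

\medskip

The question in \cite{FI} arose from primes that are sums of the squares of the
entries of a matrix in $\mathrm{SL}_2(\ZZ)$, and Theorem \ref{t:1} has a consequence
of the same kind. Let $c\neq 0$ and $h$ be integers. The pair $(-c,-c-4h)$ is
admissible. Suppose that
$$
p-c=X^2+Y^2,\qquad p-c-4h=U^2+V^2.
$$
These numbers agree modulo $4$, so we can arrange that $X\equiv U$ and
$Y\equiv V$ modulo $2$. The integers
$$
x_1=\frac{X+U}{2},\quad x_2=\frac{V+Y}{2},\quad x_3=\frac{V-Y}{2},\quad
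x_4=\frac{X-U}{2}
$$
then satisfy $x_1x_4-x_2x_3=h$ and $x_1^2+\dots+x_4^2=p-c-2h$. Hence Theorem
\ref{t:1} gives the following statement.

\begin{theorem}\label{t:3}
Let $c\neq0$. For all but at most $K$ integers $h$, the polynomial
$$
x_1^2+x_2^2+x_3^2+x_4^2+2h+c
$$
takes infinitely many prime values on the integer solutions of $x_1x_4-x_2x_3=h$.
\end{theorem}

We outline the proof of Theorem \ref{t:2}. Take $k$ shifts $b_1,\dots,b_k\in\cB$
and restrict to those $n\asymp x$ for which no $n+b_i$ has a prime factor below
$x^{1/u}$, apart from a fixed divisor. A sieve can impose all of these conditions
provided that $u$ is much larger than $k$. Iwaniec's method \cite{I72} then shows
that many such $n$ are prime and have $n+a\in\cS$, with a constant that does not
depend on $k$. We next show, by a second moment, that for nearly all $n$ in a
slightly larger sifted set, several of the numbers $n+b_i$ lie in $\cS$. This step
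involves neither primality nor more than two shifts at a time.

If membership of $\cS$ is detected by the representation function $r(n+b_i)$, each
shift has relative variance of order $u$, and $k$ shifts are too few. We therefore
damp the medium-sized prime factors, which lowers the variance to order $\sqrt{u}$,
and we take $u=k^{3/2}$. Damping $r$ in this spirit is an idea of Hooley
\cite{H71}, and it is used in a second moment over shifts by McGrath \cite{McG}.

\section{Preliminaries}

In this section we deduce Theorem \ref{t:2} from two estimates, Lemmas
\ref{l:moment} and \ref{l:primes}, which are proved in \S\ref{s:moment} and
\S\ref{s:primes}.

Let $\chi$ be the non-principal character modulo $4$. We call a prime $p$
\emph{split} if $\chi(p)=1$ and \emph{inert} if $\chi(p)=-1$. Our parameters are
chosen in the following order: a small absolute constant $\eta\leq10^{-3}$, a large
absolute integer $v\geq10^4$, an integer $k\geq v$ that is large in terms of
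$\eta,v,\ell$, the shifts $b_1,\dots,b_k$, and a large number $w$. Finally
$x\to\infty$. Implied constants are absolute, and in particular independent of all
these parameters, unless they carry the subscript $*$. In that case they may depend
on $a$, on the parameters and on $\ve$. The notation $o(1)$ refers to $x\to\infty$
with the parameters fixed.

We first dispose of the small primes.

\begin{lemma}\label{l:local}
Suppose that $\#\cB\geq 2+64k\prod_{2<p\leq k+2}p^3$. Then there are distinct
$b_1,\dots,b_k\in\cB\setminus\{0,a\}$ with the following property. For any
$w\geq k+2$, put $W=\prod_{p\leq w}p^6$. There is an integer $n_0$ coprime to $W$,
and for each $h\in\{a,b_1,\dots,b_k\}$ there is a divisor $\Delta_h\in\cS$ of
$16\prod_{2<p\leq w}p^2$, such that whenever $n\equiv n_0\bmod{W}$ we have
\begin{equation}\label{eq:local}
n+h=\Delta_h m,\qquad (m,W)=1,\qquad m\equiv1\bmod{4}.
\end{equation}
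\end{lemma}

\begin{proof}
By the pigeonhole principle we may take $b_1,\dots,b_k$ to be congruent to one
another modulo $64\prod_{2<p\leq k+2}p^3$. Write $b=b_1$.

Call an integer \emph{good} if it equals $2^jm$ with $j\leq4$ and
$m\equiv1\bmod{4}$. This depends only on its class modulo $64$. We claim that there
is an odd $n_0$ for which $n_0+a$ and $n_0+b$ are good. Observe that for any odd
$d$ there is a $t\equiv1\bmod{4}$ such that $t+d\equiv2\bmod{8}$ or
$t+d\equiv4\bmod{16}$. This proves the claim when $a-b$ is odd. If $a$ and $b$ are
even, then $a\equiv b\bmod{4}$ and we take $n_0=1-a$. If $a$ and $b$ are odd, write
$b-a=2^jd$ with $d$ odd. For $j\geq3$ we take $n_0+a=2$. For $j\in\{1,2\}$ we take
$n_0+a=2^jt$, with $t$ as in the observation. This proves the claim.

For $2<p\leq k+2$ choose $n_0\not\equiv0,-a\bmod{p}$. If it happens that
$p\mid n_0+b$, we lift $n_0$ so that $n_0+b\equiv p^2\bmod{p^3}$. For
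$k+2<p\leq w$ choose $n_0$ outside the classes $0,-a,-b_1,\dots,-b_k$ modulo $p$.
The lemma follows from the Chinese remainder theorem.
\end{proof}

We fix $w\geq10k$, larger than all differences of the numbers $0,a,b_1,\dots,b_k$.
These numbers are then distinct modulo every prime $p>w$. By Mertens' theorem we
may also assume that
\begin{equation}\label{eq:dim}
\prod_{w_1\leq p<w_2}\Big(1-\frac1p\Big)^{-3k}\leq
2\Big(\frac{\log w_2}{\log w_1}\Big)^{3k}\qquad(w\leq w_1<w_2).
\end{equation}
Put
$$
u=k^{3/2},\qquad z=x^{1/u},\qquad y=x^{1/v},\qquad D=z^{30k}=x^{30/\sqrt{k}}.
$$
Thus $z<y$, and we take $k$ so large that $D\leq x^{\eta/2}$. For $p>w$ let
$$
\nu(p)=1+\one_{p\text{ inert}}+k\one_{p<z},
$$
and define
$$
V(t)=\prod_{w<p<t}\Big(1-\frac{\nu(p)}{p}\Big),\qquad M=\frac{xV(x)}{W}.
$$
Mertens' theorem for the progressions modulo $4$ gives
\begin{equation}\label{eq:V}
V(t)\asymp V(x)\Big(\frac{\log x}{\log t}\Big)^{3/2}\quad(z\leq t\leq x),
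\qquad M\gg_*\frac{x}{(\log x)^{k+3/2}}.
\end{equation}

All of our sieve problems have dimension about $k$ below $z$ and bounded dimension
above $z$. The next lemma handles them with constants that are free of $k$. Let
$(\alpha_n)$ be a finite sequence of non-negative numbers, let $z\leq t\leq x$, and
for each prime $w<p<t$ let $\theta_p:\ZZ\to[0,1]$ be a function. For square-free
$d$ composed of these primes put $\theta_d=\prod_{p\mid d}\theta_p$, and write
$$
\sum_n\alpha_n\theta_d(n)=g(d)X+R_d.
$$
Here $X>0$, and $g$ is a multiplicative function which we assume to satisfy
\begin{equation}\label{eq:g}
0\leq g(p)\leq\frac{2k}{p}\quad(p<z),\qquad
0\leq g(p)\leq\frac{10}{p}\quad(p\geq z).
\end{equation}
Set
$$
S=\sum_n\alpha_n\prod_{w<p<t}(1-\theta_p(n)),\qquad
G=\prod_{w<p<t}(1-g(p)),\qquad R(E)=\sum_{d\leq DE}|R_d|.
$$

\begin{lemma}\label{l:sieve}
Let $E=t^s$.
\begin{enumerate}
\item[(i)] If $s\geq100$, then $S=XG\big(1+O(e^{-s}+e^{-k})\big)+O(R(E))$.
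\item[(ii)] Suppose that $1\leq s\leq2$ and that
$g(p)=\one_{p\text{ inert}}/(p-1)$ for $z\leq p<t$. Then
$$
S\geq XG\big(c_0\sqrt{s-1}+O(e^{-k})+o(1)\big)-R(E),
$$
for an absolute constant $c_0>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
This is an ordinary sieve problem. Indeed, for each $n$ and each set $Q$ of primes
in $(w,t)$, we may give the integer $\prod_{p\in Q}p$ the weight
$\alpha_n\prod_{p\in Q}\theta_p(n)\prod_{p\notin Q}(1-\theta_p(n))$.

We use the fundamental lemma in the form \cite[Theorem 6.9]{Opera}. It says that if
$$
\prod_{w_1\leq p<w_2}(1-g(p))^{-1}\leq2\Big(\frac{\log w_2}{\log w_1}\Big)^{\kappa}
$$
throughout the sifting range, and if $s\geq9\kappa+1$, then sifting by the primes
below $T$ gives the expected main term with relative error at most
$2^{10}e^{9\kappa-s}$, together with a remainder of size at most
$\sum_{d\leq T^s}|R_d|$.

Let $\alpha_n'=\alpha_n\prod_{w<p<z}(1-\theta_p(n))$ and
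$G_0=\prod_{w<p<z}(1-g(p))$. For $d$ composed of primes in $[z,t)$ we sift the
sequence $\alpha_n\theta_d(n)$ by the primes below $z$. By \eqref{eq:dim} and
\eqref{eq:g} we can take $\kappa=3k$ and level $D=z^{30k}$. We obtain
$$
\sum_n\alpha_n'\theta_d(n)=g(d)XG_0+R_d',\qquad
|R_d'|\leq2^{10}e^{-3k}g(d)XG_0+\sum_{d'\leq D}|R_{dd'}|,
$$
where $d'$ is composed of primes below $z$. Now $\sum_dg(d)\ll u^{10}$ and
$G_0\ll u^{10}G$, by \eqref{eq:g}. Since $u^{20}e^{-3k}\ll e^{-k}$, it follows that
$$
\sum_{d\leq E}|R_d'|\leq R(E)+O(e^{-k}XG).
$$
It remains to sift $(\alpha_n')$ by the primes in $[z,t)$, with level $E$. For (i)
we use the fundamental lemma with $\kappa=11$. For (ii) we use the half-dimensional
sieve \cite{I76,I80}. This gives the lower bound
$XG(f(s)+o(1))-\sum_{d\leq E}|R'_d|$, where
$$
f(s)=\sqrt{\frac{e^\gamma}{\pi s}}\int_1^s\frac{\mathrm{d}\xi}{\sqrt{\xi(\xi-1)}}
\gg\sqrt{s-1}
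$$
for $1\leq s\leq2$.
\end{proof}

Let $\cN=\{n\in(x,2x]:n\equiv n_0\bmod{W}\}$. Let $\cR$ be the set of $n\in\cN$
such that
\begin{itemize}
\item $n$ has no prime factor in $(w,y)$;
\item $n+a$ has no inert prime factor in $(w,y)$;
\item none of $n+b_1,\dots,n+b_k$ has a prime factor in $(w,z)$.
\end{itemize}
Thus $\cR$ is obtained from $\cN$ by removing $\nu(p)$ classes modulo each prime
$w<p<y$. Define
$$
\rho(m)=\sum_{\substack{d\mid m\\(d,W)=1}}\chi(d).
$$
If $r(m)$ is the number of representations of $m$ as a sum of two squares, then
\eqref{eq:local} shows that
\begin{equation}\label{eq:rho}
r(n+b_i)=r(\Delta_{b_i})\rho(n+b_i)\qquad(n\in\cN),
\end{equation}
where $r(\Delta_{b_i})>0$. Let $\omega_i(n)$ be the number of split primes
$p\in[z,y)$ dividing $n+b_i$, and put
$$
F_i(n)=2^{-\omega_i(n)}\rho(n+b_i).
$$
For $n\in\cN$ this is non-negative, and it vanishes unless $n+b_i\in\cS$. For
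$I\subset\{1,\dots,k\}$ let
$$
S_I=\sum_{n\in\cR}\prod_{i\in I}F_i(n).
$$
Our first estimate says that the $F_i$ are nearly uncorrelated on $\cR$.

\begin{lemma}\label{l:moment}
Let $\mu=2\sqrt{v/u}$. For $|I|\leq2$ we have
$$
S_I=\mu^{|I|}\,\frac{xV(y)}{W}\big(1+O(e^{-v/100})\big).
$$
\end{lemma}

Let $\cP$ be the set of primes $n\in\cN$ such that $n+a$ has no inert prime factor
exceeding $w$, and such that no $n+b_i$ has a prime factor in $(w,z)$. Then
$\cP\subset\cR$, and $n+a\in\cS$ for each $n\in\cP$, by \eqref{eq:local}.

\begin{lemma}\label{l:primes}
There is an absolute constant $c_1>0$ such that $\#\cP\geq c_1M$, provided that $k$
exceeds an absolute constant.
\end{lemma}

We now deduce Theorem \ref{t:2}. Let $\cR'$ be the set of $n\in\cR$ such that
$p^2\mid n+b_i$ for some $i$ and some $p\geq z$. Then $\#\cR'\ll kx/z=o(M)$. For
$n\in\cR$ the integer $(n+b_i)/\Delta_{b_i}$ has at most $u+1$ prime factors,
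counted with multiplicity, so that $F_i(n)\leq2^{u+1}$. If $n\notin\cR'$ then this
integer is square-free. In that case each of its prime factors below $y$
contributes a factor $0$ or $1$ to $F_i(n)$, and there are at most $v$ others.
Hence
\begin{equation}\label{eq:sup}
F_i(n)\leq2^v\qquad(n\in\cR\setminus\cR').
\end{equation}
By Lemma \ref{l:moment} and \eqref{eq:V} it follows that
$$
\sum_{n\in\cR}F_i(n)^2\leq2^vS_{\{i\}}+o(M)\ll2^v\mu v^{3/2}M.
$$
Write $F=F_1+\dots+F_k$. We have
$$
\sum_{n\in\cR}(F(n)-k\mu)^2=\sum_{i}\sum_{n\in\cR}F_i(n)^2+
\sum_{i\neq j}S_{\{i,j\}}-2k\mu\sum_iS_{\{i\}}+k^2\mu^2S_\emptyset.
$$
When Lemma \ref{l:moment} is applied to the last three terms, the main terms add up
to $-k\mu^2xV(y)/W$, which is negative. Therefore
$$
\sum_{n\in\cR}(F(n)-k\mu)^2\ll v^{3/2}M\big(k^2\mu^2e^{-v/100}+2^vk\mu\big).
$$
Since $k\mu=2v^{1/2}k^{1/4}$, we conclude that
$$
\#\{n\in\cR:F(n)<k\mu/2\}\ll v^{3/2}\big(e^{-v/100}+2^vk^{-1/4}\big)M.
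$$
The implied constant is absolute. We choose first $v$ and then $k$ so large that
this set has at most $c_1M/3$ elements, and also so that $k\mu/2\geq2^v\ell$.

By Lemma \ref{l:primes}, at least $c_1M/2$ elements $n\in\cP\setminus\cR'$ satisfy
$F(n)\geq2^v\ell$. For each of them, \eqref{eq:sup} shows that at least $\ell$ of
the values $F_i(n)$ are non-zero, so that at least $\ell$ of the numbers $n+b_i$ lie
in $\cS$. As $k$ depends only on $\ell$, Theorem \ref{t:2} follows from
\eqref{eq:V}, with
$$
K(\ell)=2+64k\prod_{2<p\leq k+2}p^3.
$$

\section{Analysis of $S_I$}\label{s:moment}

Here we prove Lemma \ref{l:moment}. We need an asymptotic formula for correlations
of $\rho$ in arithmetic progressions, for which any polynomial dependence on the
modulus will do. For $p>w$ put
$$
\sigma_p(m)=1-\frac{\chi(p)}{p}+\chi(p)\one_{p\mid m},\qquad
L=\prod_{p>w}\Big(1-\frac{\chi(p)}{p}\Big)^{-1}.
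$$
For $|I|\leq2$, let $\kappa_{p,I}=1-p^{-2}$ if $|I|=2$ and let $\kappa_{p,I}=1$
otherwise. Define
$$
C_I=(2L)^{|I|}\prod_{p>w}\kappa_{p,I},\qquad
\sigma_{p,I}(c)=\kappa_{p,I}^{-1}\prod_{i\in I}\sigma_p(c+b_i).
$$
The $b_i$ are distinct modulo $p$, and so a direct calculation gives
\begin{equation}\label{eq:mean}
\frac1p\sum_{c\bmod{p}}\sigma_{p,I}(c)=1.
\end{equation}

\begin{lemma}\label{l:corr}
Let $|I|\leq2$, let $q\leq x$ be square-free and coprime to $W$, and let
$c\in\ZZ$. Then
$$
\sum_{\substack{n\in\cN\\n\equiv c\bmod{q}}}\prod_{i\in I}\rho(n+b_i)
=\frac{C_Ix}{Wq}\prod_{p\mid q}\sigma_{p,I}(c)+O_*(qx^{9/10}).
$$
\end{lemma}

\begin{proof}
The case $I=\emptyset$ is trivial. Let $N(c;Q)$ be the number of solutions of
$x_1^2+x_2^2\equiv c\bmod{Q}$. Tolev \cite{Tol} has shown that
\begin{equation}\label{eq:tolev}
\sum_{\substack{m\leq T\\m\equiv c\bmod{Q}}}r(m)=\frac{\pi N(c;Q)}{Q^2}T
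+O\big((Q^{1/2}+T^{1/3})(c,Q)^{1/2}\tau(Q)^4(\log T)^4\big).
\end{equation}
The function $N(c;Q)/Q$ is multiplicative in $Q$, and its values are classical. If
$p$ is odd and $j>v_p(c)$, then
$$
\frac{N(c;p^j)}{p^j}=\Big(1-\frac{\chi(p)}{p}\Big)\sum_{0\leq i\leq v_p(c)}\chi(p)^i.
$$
Moreover $N(c;p)/p=\sigma_p(c)$ for $p>w$, and $N(c;64)/64=2$ when $c$ is good in
the sense of the proof of Lemma \ref{l:local}. Since $L(1,\chi)=\pi/4$, we find
that
$$
\frac{\pi N(n_0+b_i;W)}{W}=2L\,r(\Delta_{b_i}).
$$
Let $J\subset(x,2x]$ be an interval. Let $q'\leq x^2$ be coprime to $W$, and assume
that $p^2\nmid q'$ whenever $p\mid c'+b_i$. Then \eqref{eq:rho} and
\eqref{eq:tolev} give
\begin{equation}\label{eq:single}
\begin{split}
\sum_{\substack{n\in\cN\cap J\\n\equiv c'\bmod{q'}}}\rho(n+b_i)
={}&\frac{2L|J|}{Wq'}\prod_{p\mid q'}\sigma_p(c'+b_i)\\
&+O_*\big((q'^{1/2}+x^{1/3})(c'+b_i,q')^{1/2}x^\ve\big).
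\end{split}
\end{equation}
This settles the case $|I|=1$.

Now let $I=\{i,j\}$. For $n\in\cN$ the integer $m=(n+b_j)/\Delta_{b_j}$ is $1$
modulo $4$, whence
$$
\rho(n+b_j)=2\sum_{\substack{d\mid m\\d^2<m}}\chi(d)+O(\one_{m\text{ is a square}}).
$$
The squares contribute $O_*(x^{1/2+\ve})$ in total. Fix $d\leq\sqrt{3x}$ coprime
to $W$. The conditions on $n$ are that $n\equiv c\bmod{q}$, that
$n\equiv-b_j\bmod{d}$, and that $n$ lies in
$$
J_d=\{\xi\in(x,2x]:\xi+b_j>\Delta_{b_j}d^2\}.
$$
The congruences are compatible exactly when $(d,q)\mid c+b_j$, and they then define
a class $c'$ modulo $q'=[q,d]$. No prime dividing $d$ divides $c'+b_i$. Thus
\eqref{eq:single} applies, with $(c'+b_i,q')\leq q$. The errors sum to
$O_*(qx^{5/6+\ve})$, and the main terms sum to
\begin{equation}\label{eq:mainterm}
\frac{4L}{Wq}\prod_{p\mid q}\sigma_p(c+b_i)\sum_{d}\frac{\chi(d)\lambda(d)}{d}|J_d|.
\end{equation}
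Here $\lambda(d)=\prod_{p\mid d}\lambda(p)$, with
$$
\lambda(p)=\begin{cases}
0,&\mbox{if $p\mid W$, or if $p\mid q$ and $p\nmid c+b_j$},\\
p,&\mbox{if $p\mid q$ and $p\mid c+b_j$},\\
1-\chi(p)/p,&\mbox{if $p\nmid qW$}.
\end{cases}
$$
We have $\lambda=1*\beta$, where $\beta$ is multiplicative, is supported on
square-free integers and has $\beta(p)=\lambda(p)-1$. In particular
$\sum_m|\beta(m)|m^{-1/2}\ll_*q$. Using
$\sum_{d\leq T}\chi(d)/d=L(1,\chi)+O(1/T)$, we deduce that
$$
\sum_{d<T}\frac{\chi(d)\lambda(d)}{d}=\Gamma+O_*(qT^{-1/2}),
$$
where
$$
\Gamma=L(1,\chi)\prod_p\Big(1+\frac{\chi(p)\beta(p)}{p}\Big)
=L\prod_{p\mid q}\sigma_p(c+b_j)\prod_{p\nmid qW}\Big(1-\frac1{p^2}\Big).
$$
On writing $|J_d|$ as an integral over $\xi\in(x,2x]$, we see that the sum over $d$
in \eqref{eq:mainterm} is $\Gamma x+O_*(qx^{3/4})$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:moment}]
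We apply Lemma \ref{l:sieve}(i) with $t=y$ and $E=x^{1/100}$, so that $s=v/100$.
Take $\alpha_n=\prod_{i\in I}\rho(n+b_i)$ for $n\in\cN$. Let $\theta_p$ equal $1$
on the $\nu(p)$ classes removed in the definition of $\cR$. If $p\geq z$ is split,
let $\theta_p$ also equal $\frac12$ on the classes $-b_i$ with $i\in I$. Let it
vanish elsewhere. With these choices $S=S_I$.

By Lemma \ref{l:corr} we may take
$$
X=\frac{C_Ix}{W},\qquad g(p)=\frac1p\sum_{c\bmod{p}}\theta_p(c)\sigma_{p,I}(c),
\qquad R_d\ll_*d^2x^{9/10}.
$$
Hence $R(E)\ll_*(DE)^3x^{9/10}\leq x^{19/20}$, which is negligible.

Suppose that $p<z$. On each class that is not removed, none of the $c+b_i$ is
divisible by $p$. Thus \eqref{eq:mean} yields
$$
1-g(p)=\kappa_{p,I}^{-1}\Big(1-\frac{\nu(p)}{p}\Big)
\Big(1-\frac{\chi(p)}{p}\Big)^{|I|}.
$$
Suppose next that $z\leq p<y$. We have $\sigma_{p,I}(c)=1+O(1/p)$ where
$\theta_p(c)=1$, and $\sigma_{p,I}(c)=2+O(1/p)$ where $\theta_p(c)=\frac12$. Hence
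$$
g(p)=\frac{\nu(p)+|I|\one_{p\text{ split}}}{p}+O\Big(\frac1{p^2}\Big).
$$
These formulae show that \eqref{eq:g} holds. They also give
\begin{align*}
C_IG&=(1+o(1))\,V(y)\Bigg(2L\prod_{w<p<z}\Big(1-\frac{\chi(p)}{p}\Big)
\prod_{\substack{z\leq p<y\\p\text{ split}}}\Big(1-\frac1p\Big)\Bigg)^{|I|}\\
&=(1+o(1))\,V(y)\Big(2\sqrt{\frac{\log z}{\log y}}\Big)^{|I|}.
\end{align*}
Since $\log z/\log y=v/u$ and $k\geq v$, the lemma follows.
\end{proof}

\section{Analysis of $\cP$}\label{s:primes}

It remains to prove Lemma \ref{l:primes}. We follow Iwaniec \cite{I72}, combining
the half-dimensional sieve with an upper bound for the integers that have two large
inert prime factors. What matters is that the conditions on $n+b_1,\dots,n+b_k$
enter both estimates only through $M$.

Put $Z=x^{1/2-2\eta}$. Let $\cP_0$ be the set of primes $n\in\cN$ such that $n+a$
has no inert prime factor in $(w,Z)$, and such that no $n+b_i$ has a prime factor
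in $(w,z)$. Then $\cP\subset\cP_0$, and Lemma \ref{l:primes} follows from the next
result on fixing $\eta$ to be sufficiently small.

\begin{lemma}
If $k$ is sufficiently large in terms of $\eta$, then
$$
\#\cP_0\gg\eta^{1/2}M,\qquad \#(\cP_0\setminus\cP)\ll\eta^{3/2}M.
$$
\end{lemma}

\begin{proof}
For the first bound we use Lemma \ref{l:sieve}(ii) with $t=Z$ and
$E=x^{1/2-\eta}$, so that $1+2\eta\leq s\leq2$. Let $(\alpha_n)$ be the indicator
function of the primes in $\cN$. Let $\theta_p$ be the indicator function of the
class $-a$, if $p$ is inert, together with the classes $-b_1,\dots,-b_k$, if $p<z$.
These are $\nu(p)-1$ distinct non-zero classes. Accordingly we take
$$
X=\frac{1}{\varphi(W)}\int_x^{2x}\frac{\mathrm{d}\xi}{\log\xi},\qquad
g(p)=\frac{\nu(p)-1}{p-1}.
$$
The remainder $R_d$ is a sum of at most $(k+1)^{\omega(d)}$ error terms in the prime
number theorem for reduced classes modulo $Wd$. We have $DE\leq x^{1/2-\eta/2}$.
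The Bombieri--Vinogradov theorem and Cauchy's inequality therefore give
$R(E)\ll_*x(\log x)^{-k-2}=o(M)$. Since $(1-g(p))(1-1/p)=1-\nu(p)/p$, we also have
$$
XG=(1+o(1))\frac{xV(Z)}{W\log x}\prod_{p<Z}\Big(1-\frac1p\Big)^{-1}\gg M.
$$
This proves the first bound, once $e^{-k}$ is small compared with $\eta^{1/2}$.

Now let $n\in\cP_0\setminus\cP$. The integer $(n+a)/\Delta_a$ is coprime to $W$, is
at most $3x$ and is $1$ modulo $4$. It therefore has an even number of inert prime
factors, counted with multiplicity. They are all at least $Z$, and so there are
exactly two. Thus
$$
n+a=\Delta_a\,m\,p_1p_2,\qquad Z\leq p_1\leq p_2,\qquad p_1\leq\sqrt{3x},
$$
where $m\leq x^{5\eta}$ is composed of split primes exceeding $w$.

Fix $m$ and $p_1$. We bound the number of corresponding $n$ by Lemma
\ref{l:sieve}(i), with $t=x^{1/1000}$ and $E=x^{1/10}$. Let $(\alpha_n)$ be the
indicator function of the $n\in\cN$ with $mp_1\mid n+a$. For $p\mid m$ take
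$\theta_p=0$ and $g(p)=0$. For the other primes $w<p<t$, let $\theta_p$ be the
indicator function of the classes $0$ and $-a$, together with $-b_1,\dots,-b_k$ if
$p<z$. Every $n$ that we wish to count survives this sieve. We have
$$
X=\frac{x}{Wmp_1}\geq x^{2/5},\qquad
g(p)=\frac{\nu(p)+\one_{p\text{ split}}}{p}\quad(p\nmid m),\qquad |R_d|\leq d.
$$
Hence $R(E)\leq x^{1/4}=o(XG)$. Moreover $V(t)\ll V(x)$, by \eqref{eq:V}. The
number of $n$ is therefore
$$
\ll XG\ll\frac{M\psi(m)}{mp_1}
\prod_{\substack{w<p<t\\p\text{ split}}}\Big(1-\frac1p\Big),\qquad
\text{where }\ \psi(m)=\prod_{p\mid m}\Big(1-\frac{k+2}{p}\Big)^{-1}.
$$
We have $\sum_{Z\leq p_1\leq\sqrt{3x}}1/p_1\ll\eta$. Since $w\geq10k$, we also have
$$
\sum_m\frac{\psi(m)}{m}\leq\prod_{\substack{w<p\leq x^{5\eta}\\p\text{ split}}}
\Big(1-\frac1p\Big)^{-1}\Big(1+O\Big(\frac{k}{p^2}\Big)\Big)
\ll\eta^{1/2}\prod_{\substack{w<p<t\\p\text{ split}}}\Big(1-\frac1p\Big)^{-1}.
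$$
Summing over $m$ and $p_1$ now gives the second bound.
\end{proof}

This establishes Lemma \ref{l:primes}, and with it Theorem \ref{t:2}.

\end{document}
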